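# On the Spectrum of Hecke Type Operators related to some Residually Finite Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely generated group of automorphisms of a locally finite rooted tree whose Markov operator has a spectral gap with transcendental label. The Baum–Connes conjecture without coefficients therefore fails for a residually finite, and in particular sofic, group. The group has property (T) and weakly contains expanders. The spectrum is located by decomposing the operator along percolation clusters of almost commuting projections.

## 1. Introduction

### 1.1. Markov Operators and Gaps

Let $\Lambda$ be a group with a finite symmetric generating set $S$. Let $M=|S|^{-1}\sum_{s\in S}s$ be its Markov operator on $\ell^2(\Lambda)$, and let $\mu$ be the Kesten spectral measure of $M$.

If $\lambda\notin\operatorname{spec}M$, the spectral projection of $(\lambda,\infty)$ belongs to $C^*_r(\Lambda)$. Its trace $\mu((\lambda,\infty))$ is the *label* of the gap containing $\lambda$. By Lück's theorem [Lü, Theorem 0.3], every class in the image of the Baum–Connes assembly map has rational trace. A gap with irrational label thus disproves the conjecture for $\Lambda$.

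### 1.2. Examples

Bartholdi and Grigorchuk [BG] found Cantor spectra on Schreier graphs of groups acting on rooted trees. They proposed to seek a counterexample to the Baum–Connes conjecture among such groups, by producing gaps in the regular representation. Recall that a countable group acts faithfully on a locally finite rooted tree exactly when it is residually finite.

The conjecture with coefficients was disproved in [HLS], using Gromov's groups containing expanders [Gr]. Counterexamples without coefficients appeared in 2026. OpenAI constructed a projection of irrational trace [OA1] and a nontrivial projection over a torsion-free group [OA2], and Yu prescribed the trace [Yu].

These constructions rest on graphical presentations built from expanders. To our knowledge, none of the resulting groups is known to be residually finite, or even sofic. Osajda [Os2] obtained residually finite groups by replacing the defining graphs with covers that carry walls. This destroys expansion, which is what creates the gap.

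### 1.3. Main Results

**Theorem 1.1.** *For every $\varepsilon\in(0,\frac12)$ there are a residually finite group $\Lambda$ with property (T) and a finite symmetric generating set $S$ with the following properties, where $r=\|M\|$.*

1. *The spectrum of $M$ lies in $[-\varepsilon r,\varepsilon r]\cup[(1-\varepsilon)r,r]$.*
2. *The Kesten measure of $[(1-\varepsilon)r,r]$ is transcendental.*
3. *The assembly map $K_0^\Lambda(\underline E\Lambda)\to K_0(C_r^*\Lambda)$ is not surjective.*
4. *The Cayley graph of $\Lambda$ weakly contains a family of expanders.*

So the Baum–Connes conjecture does fail among groups acting on rooted trees. Our group has torsion and our tree has unbounded valency. Question 4 of [BG], which asks for a torsion-free group on a regular tree, remains open.

The method is as follows. We do not kill the cycles of the expanders. We construct a residually finite group $G$ in which these cycles, together with "lamps" of order 3 placed at the vertices, generate a finite group. That finite group is already generated by the lamps along any long path.

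We then replace each subgroup of $G$ by a group of elementary matrices. The averaging projections of the new groups almost commute, with an error exponentially small in the number of shared lamps. This restores the expansion.

Several ideas are borrowed:

- Reading the trace off a sum over expanders is from [OA1].
- Preserving finite quotients along a sequence of cubulated groups is from [Os2].
- Filling the intersections of a subgroup before the subgroup itself is from the appendix of [Ag], and lifting polygons appears in [DHS].
- The angle estimates follow [DJ, EJ], and the use of large matrix rings follows [Ka].
- Cluster decompositions for commuting lamps appear in [LNW].

### 1.4. Notation

Paths are non-backtracking. Distances are written $|x-y|$. A subset of a graph is *convex* if it contains every geodesic between two of its points. Rings are unital, and $\mathrm{EL}_3(R)$ is generated by the elementary matrices $e_{ij}(a)$, $a\in R$.

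### 1.5. Guide to Quick Reading

A reader who accepts Proposition 2.1 may skip §§2.3–2.5, which contain all the hyperbolic geometry.

## 2. Groups acting on rooted trees

### 2.1. Labelled Graphs

Let $d=q+1$, where $q\equiv1\pmod 4$ is a large prime. By [LPS] there are connected $d$-regular graphs with girth tending to infinity, with bounded ratio of diameter to girth, and with all eigenvalues other than $d$ in $[-2\sqrt d,2\sqrt d]$.

By [Os1, Theorem 2.7], the oriented edges of an infinite subfamily $\mathcal X$ can be labelled by a finite alphabet with formal inverses, so that:

- reversing an edge inverts its label, and the edges leaving a vertex have distinct labels;
- for each $\Theta\in\mathcal X$ there is $L(\Theta)$ such that the label of a path of length $L(\Theta)$ in $\Theta$ labels no other path in $\mathcal X$.

Put $k=(100d)^2$ and define a finite connected graph $B$. Its vertices, called *types*, are the pairs $\tau=(J,i)$, where $J$ is a set of $d$ letters and $1\le i\le k$. Whenever $a\in J$ and $a^{-1}\in J'$, there is an edge with letter $a$ from $(J,i)$ to $(J',i')$, whose reverse has letter $a^{-1}$. Let $\Delta$ be the maximal degree of $B$.

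A colouring $i:V(\Theta)\to\{1,\dots,k\}$ defines an immersion $\Theta\to B$. It sends $v$ to its set of outgoing labels together with $i(v)$.

Let $F$ be the free product of the free group on the edges of $B$ (with $\bar e=e^{-1}$) and of groups $T_\tau=\langle t_\tau\rangle$ of order 3, one for each type. Let $\mathcal T$ be the universal cover of $B$, with a root. For $v\in\mathcal T$, let $g_v\in F$ be the word read from the root to $v$. The *lamp* at $v$ is
$$T_v=g_vT_{\tau(v)}g_v^{-1}.$$
For a subtree $Z$, put $F_Z=\langle T_v:v\in Z\rangle$. It is the free product of these lamps. The deck group $\pi_1B<F$ acts on $\mathcal T$, and $g_{\gamma v}=\gamma g_v$.

A *fork* consists of two edges of $\mathcal T$ leaving one vertex with the same letter. A subtree without forks has degrees at most $d$.

### 2.2. The Group $G$

Suppose given distinct coloured graphs $\Theta_n\in\mathcal X$ and integers $L_n\ge\max(L(\Theta_n),2)$. A *cell* of $\Theta_n$ is a lift to $\mathcal T$ of the universal cover of $\Theta_n$. A *critical path* is a path of length $L_n$ in such a cell.

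A critical path lies in exactly one cell. The cells of $\Theta_n$ form one $\pi_1B$-orbit. Fix one of them, $C_n$; then $C_n/\operatorname{Stab}(C_n)=\Theta_n$.

**Proposition 2.1.** *Let $\psi:\mathbb N\to\mathbb N$ be any function. There are $\Theta_n$ and $L_n$ as above, a quotient $G$ of $F$, and finite quotients $Q_0\leftarrow Q_1\leftarrow\cdots$ of $G$, of strictly increasing orders and separating its elements, with the following properties. Here $K_Z$ denotes the image of $F_Z$.*

1. *The lamps at the two ends of a fork generate $G$. So do $T_\tau$ and $T_{\tau'}$ for $\tau\ne\tau'$.*
2. *For a cell $C$, the group $K_C$ is finite and contains the image of $\operatorname{Stab}(C)$. Moreover $K_C=K_\omega$ for every critical path $\omega\subset C$.*
3. *Let $\omega$ be a path with $\ell$ vertices that contains no critical path. If $K_\omega$ is finite, its image in each $Q_m$ has order at least $\min(\ell,|Q_m|)$.*
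4. *$K_{C_n}$ embeds in $Q_n$, and $|K_{C_n}|\ge\psi(|Q_{n-1}|)$.*

### 2.3. Quotients of Hyperbolic Groups

Call a hyperbolic group *cubulated* if a subgroup of finite index acts freely and cocompactly on a CAT(0) cube complex. We use four known results.

**(H1)** Quasiconvex subgroups of cubulated hyperbolic groups are separable [Ag, HW].

**(H2)** Let $H$ be an almost malnormal quasiconvex subgroup of a cubulated hyperbolic group $G$. Then $H$ has a finite-index subgroup $\dot H$ such that $G/\langle\!\langle N\rangle\!\rangle$ is hyperbolic and cubulated for every finite-index $N\lhd H$ contained in $\dot H$ [Wi, AGM].

**(H3)** Let $\langle X\mid Y_1,\dots,Y_s\rangle$ be a $C'(1/20)$ cubical presentation with $X$ and the $Y_i$ compact. Suppose each $Y_i$ deformation retracts to a closed geodesic. Suppose each hyperplane of $Y_i$ has contractible complement and an embedded carrier of diameter less than $1/20$ of the systole of $Y_i$. Then the presented group acts properly and cocompactly on a CAT(0) cube complex [FW, Theorem 3.5].

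**(H4)** Given finitely many quasiconvex subgroups of infinite index in a hyperbolic group, some element of infinite order has no nontrivial power conjugate into any of them [Mi].

If no nontrivial power of $u$ is conjugate into a quasiconvex subgroup $W$, then $\langle u\rangle$ fellow-travels the cosets $gW$ for a uniformly bounded distance only. Otherwise two powers of $u$ would lie in the same set $gWb$, by the pigeonhole principle.

A *move* is a quotient $\bar G=G/\langle N_O\rangle$ of a $\delta$-hyperbolic group of one of the two kinds below. The sets $O$ are called *cones*. Their images in $\bar G$ have bounded diameter.

- **(a)** The cones are the translates of a set on which an almost malnormal quasiconvex subgroup $H$ acts cocompactly. The $N_O$ are the corresponding conjugates of a finite-index subgroup $N\lhd H$ without short nontrivial elements.
- **(b)** The cones are the lines labelled by $r^\infty$, and the $N_O$ are the corresponding conjugates of $\langle r\rangle$. Here $r$ ranges over finitely many long, uniformly quasigeodesic cyclic words satisfying Olshanskii's small cancellation condition with a small enough parameter. The quotient is hyperbolic [Ol].

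Both kinds satisfy Greendlinger's lemma in the following form.

**(Gr)** *If $x\neq x'$ have the same image in $\bar G$, then every geodesic $[x,x']$ contains a segment $[a,b]$ of length at least $\rho$, lying within $\kappa$ of a cone $O$, such that $|a-nb|\le\frac12|a-b|$ for some $n\in N_O$.*

In case (a), $\kappa$ is independent of $N$ and $\rho$ can be made arbitrarily large. This is [DGO, Lemma 5.16] or [GM, §6], read in the word metric: shortening a passage through a horoball by a large constant divides the word distance between its ends by a large factor. In case (b), $\kappa$ depends only on $G$ and the quasigeodesic constants, and $\rho$ is a fixed fraction of the length of the shortest relator [Ol, Lemma 6.6].

**Lemma 2.2.** *Consider a move with $\rho\ge1000(\delta+1)$ and a $G$-invariant family of convex sets $Y$. Suppose each pair $(Y,O)$ is of one of two sorts:*

- *inner: $N_O$ preserves $Y$;*
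- *thin: the $2\delta$-neighbourhood of $Y$ meets the $\kappa$-neighbourhood of $O$ in diameter at most $\rho/100$.*

*Then:*

1. *Each image $\bar Y$ is convex.*
2. *An element of the kernel that preserves $Y$ lies in the group generated by the $N_O$ inner to $Y$.*
3. *Given $D$, let $\bar x,\bar x'\in\bar Y$ be sufficiently far apart, and let $\bar y,\bar y'\in\bar Y'$ satisfy $|\bar x-\bar y|,|\bar x'-\bar y'|\le D$. Then the four points lift, with the same inequalities, to $Y$ and a translate of $Y'$ by the kernel.*

*Proof.* Take $x,x'\in Y$. Lift a geodesic from $\bar x$ to $\bar x'$ to a path $\alpha$ from $x$ to a point $z$. Move $x'$ by the inner groups so as to minimize $|x'-z|$.

If $x'\ne z$, apply (Gr) to $[x',z]$. By minimality the cone is not inner, so it is thin. The segment $[a,b]$ lies within $2\delta$ of $Y\cup\alpha$. Hence $a$ and $b$ are within $\rho/20$ of points $a',b'\in\alpha$. Now
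$$|a'-b'|\ge|a-b|-\rho/10>\tfrac12|a-b|+\rho/10\ge|\bar a'-\bar b'|,$$
although $\alpha$ projects to a geodesic. So $x'=z$, which gives (1). Taking $\alpha$ trivial gives (2).

For (3), lift geodesics $[\bar x,\bar y]$ and $[\bar x',\bar y']$ to paths $\alpha$ from $x\in Y$ to $y$ and $\alpha'$ from $x'\in Y$ to $z$. Translate $Y'$ by the kernel so that it contains $y$. Choose $x'$, and a lift $y'\in Y'$, so as to minimize $|z-y'|$.

If $z\neq y'$, the cone given by (Gr) is thin for both $Y$ and $Y'$. The segment $[a,b]$ lies within $2\delta$ of $\alpha\cup\alpha'\cup Y\cup Y'$. It cannot come near both $\alpha$ and $\alpha'$, because their images are far apart while that of the cone is bounded. The same contradiction follows. ∎

Now let $G$ be infinite, hyperbolic and cubulated. Choose the action on the cube complex to be essential [CS], so that hyperplane stabilizers have infinite index. Let $Q=G/G'$ be a finite quotient, with $G'$ contained in the acting subgroup. Call $K<G$ *ample* if:

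- it is non-elementary and maps onto $Q$;
- none of its finite-index subgroups is conjugate in $G$ into a hyperplane stabilizer;
- every finite subgroup that it normalizes is normal in $G$.

**Lemma 2.3.** *If $G'$ is deep enough, every subgroup $K$ that is generated by elements of order 3 and maps onto $Q$ is ample.*

*Proof.* By (H1), we may assume that any prescribed finite list of proper quasiconvex subgroups has proper images in $Q$. Put in the list, up to conjugacy, the finite subgroups and the normalizers of the non-normal finite subgroups. Then $K$ is infinite. It is non-elementary, because it maps onto neither $\mathbb Z$ nor $D_\infty$.

Let $W$ be a hyperplane stabilizer. Consider the $K$-invariant set of cosets $gW$ whose stabilizers contain a finite-index subgroup of $K$. All of them pass uniformly close to every point on an axis of an infinite-order element of $K$. Up to translation there are therefore finitely many possibilities for this set. The stabilizer of a nonempty one is quasiconvex of infinite index. Add these stabilizers to the list. ∎

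**Lemma 2.4.** *Let $(K,x,u)$ range over a finite list, where $K$ is ample, $x\in G$, and $u\in K$ has infinite order and no nontrivial power conjugate into a hyperplane stabilizer. For suitable arbitrarily large $b$, and then all large $h$, there are relators*
$$r=xy\,u_1^{m_1}\cdots u_b^{m_b}\in G'$$
*that define a move of kind (b) with cubulated quotient. Here $y\in K$, the $u_i$ are $K$-conjugates of $u$, and the blocks $u_i^{m_i}$ have translation lengths in $[h,2h]$. The quasigeodesic constants are independent of $b$ and $h$.*

In the quotient, $x$ belongs to the image of $K$.

*Proof.* Let $E(u)$ be the maximal elementary subgroup containing $u$. Its $K$-conjugates intersect in a finite group $E$, which is normal in $G$ and hence commutes with $G'$. Choose conjugates $u_1,\dots,u_s$, $s\ge2$, with the $E(u_i)$ distinct and $\bigcap E(u_i)=E$. Repeat them periodically, with $s\mid b$. Choose $y$ so that $xy\in G'$ and $xyE(u_1)(xy)^{-1}\ne E(u_s)$.

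Take the exponents divisible enough that each block lies in $G'$ and is central in the orientation-preserving part of $E(u_i)$. Arrange also that the lengths of all blocks of all relators differ pairwise by amounts tending to infinity with $h$. Consecutive blocks have different axes, so the lines $r^\infty$ are uniform quasigeodesics.

Suppose two such lines fellow-travel along more than $2s+4$ blocks. Distinct translates of the axes have bounded overlap, so the blocks match in pairs, with equal lengths up to $O(1)$. The two lines thus belong to the same relator, and one is carried to the other by an element fixing the oriented axes of $s$ consecutive blocks. By the centrality of the blocks, this element lies in $E$, so it commutes with $r$. Pieces therefore have length $O(h)$, while relators have length at least a constant times $bh$.

Let $X$ be the quotient of the cube complex by $G'$. For each of the finitely many $G'$-classes of $G$-conjugates $r$ of the relators, take the convex hull of an axis of $r$ modulo $\langle r\rangle$. The hull lies uniformly close to the axis [SW].

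No hyperplane fellow-travels a whole block. Hence cone-pieces, wall-pieces and carriers in the hull have diameter $O(h)$. Each hyperplane of the hull crosses the axis once and is far from its $r$-translates, so its complement in the quotient is a contractible slab. For large $b$, (H3) applies to the image of $G'$. ∎

### 2.4. Leaves

The Cayley graph of $F$, with respect to the edges of $B$ and the $t_\tau$, is a tree of edges and triangles. For a subtree $Z\subset\mathcal T$, the set
$$Y_Z=\bigcup_{v\in Z}F_Zg_v$$
is a connected union of these edges and triangles, hence convex. Its left translates are the *leaves* of $Z$.

An edge of a leaf determines the types at its ends. So if $Y_Z$ and $gY_{Z'}$ share an edge, then
$$g=f\gamma f',\qquad Y_Z\cap gY_{Z'}=fY_{Z\cap\gamma Z'}\tag{1}$$
for some $f\in F_Z$, $\gamma\in\pi_1B$ and $f'\in F_{Z'}$.

At each moment of the construction we have a cubulated hyperbolic quotient $G$ of $F$ and a $\pi_1B$-invariant family of *allowed* subtrees. We also have finitely many orbits of *filled* finite subtrees, closed under passing to subtrees, whose groups $K_Z$ are finite. We maintain three conditions.

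**(A)** The images of leaves of allowed trees are convex.

**(B)** Conclusion (3) of Lemma 2.2 holds for these leaves and the map $F\to G$.

**(C)** For finite allowed $Z$, the kernel of $F_Z\to G$ lies in $[F_Z,F_Z]$. It is normally generated by the kernels belonging to the filled subtrees of $Z$.

By Lemma 2.2, (A) and (B) survive every move in which all pairs are inner or thin.

Long fellow-travelling geodesics in $F$ coincide away from their ends. So (B) and (1) give the following.

**(B′)** Let $Z$ be allowed, and let two sufficiently distant points of $\bar Y_Z$ lie within $D$ of the image of a leaf of an allowed tree. After translation by the kernel, this leaf is $fY_{Z'}$ with $f\in F_Z$, and the two points lie within $D+1$ of the image of $fY_{Z\cap Z'}$.

By (C), $|K_Z|\ge3^{|Z|}$. Let $\omega$ be an allowed, unfilled path with at least two vertices. Let $\omega^-$, $\omega^+$ and $\omega^0$ be obtained by deleting one end, the other end, and both ends. Then (C) gives
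$$K_\omega=K_{\omega^-}*_{K_{\omega^0}}K_{\omega^+}.\tag{2}$$
Abelianizing shows that the edge group is proper in both factors. So $K_{\omega^\pm}$ have infinite index in $K_\omega$.

### 2.5. Construction of $G$

*Proof of Proposition 2.1.* Start with $G=F$. Allow all subtrees without forks, and declare single vertices filled.

**Stage 0.** Let $Q=\mathbb Z/3$, with $t_\tau\mapsto1$ and edges $\mapsto0$. Its kernel is free. The subgroups generated by the pairs of lamps in part (1) are ample. Apply Lemma 2.4 to them, with $x$ ranging over the generators of $F$.

The blocks contain, at bounded intervals, a fork or a word $t_\tau^{\pm1}t_{\tau'}^{\pm1}$ with $\tau\neq\tau'$. Neither can be read in a leaf of an allowed tree. So for large $b$ all pairs are thin, and (A)–(C) persist. This secures part (1).

At the end of each stage $n\ge0$ the current group is infinite, because there are arbitrarily long allowed paths. We then choose a finite quotient $Q_n$ as in Lemma 2.3. We require it to be injective on the ball of radius $n$ and, if $n\geq1$, to map properly onto $Q_{n-1}$. Its kernel is torsion-free, and all later relators will lie in it.

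**Stage $n\ge1$** has three steps.

*Step 1: colouring.* Choose a new $\Theta_n\in\mathcal X$ of girth greater than $|Q_{n-1}|$. We colour it so that the following holds for all $m<n$:

$(*)$ the lamps on any path with $\ell$ vertices generate a subgroup of $Q_m$ of order at least $\min(\ell,|Q_m|)$.

It suffices to treat $4\le\ell\le|Q_{n-1}|$, and these paths are simple. Choose the colours independently and uniformly, and reveal them along the path. Two different colours for the next vertex produce a fork. So at most one colour keeps the next lamp inside a given proper subgroup.

If $(*)$ fails, it fails for the least $m$ at which the image is proper, and there are at most $\ell$ candidates for this $m$. The subgroup has order less than $\ell$, so it stays unchanged at $\ell/2$ steps or more. The probability of failure is thus at most
$$\ell2^\ell k^{-\ell/2}\le(4/\sqrt k)^\ell.$$
A vertex lies on at most $\ell d^\ell$ paths with $\ell$ vertices, and $\sum_\ell\ell(8d/\sqrt k)^\ell<\frac12$. The Lovász local lemma, with weights $(8/\sqrt k)^\ell$, gives the colouring.

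Choose $L_n$ greater than $L(\Theta_n)$, $|Q_{n-1}|$, $\psi(|Q_{n-1}|)$ and all earlier $L_j$. Put $C=C_n$ and $H_C=F_C\rtimes\operatorname{Stab}(C)$. This group is finitely generated and acts cocompactly on $Y_C$.

For the moves of this stage, allow the cells of $\Theta_n$, and the subtrees containing neither a fork nor a critical path of $\Theta_1,\dots,\Theta_n$. All of these were allowed before.

*Step 2: making critical paths generate.* Let $\omega$ range over the critical paths of $C$ modulo $\operatorname{Stab}(C)$. They were allowed and unfilled at the end of the previous stage. So $K_\omega$ is quasiconvex and splits as in (2), and (B′) applies to $Y_\omega$. By $(*)$ and Lemma 2.3, $K_\omega$ is ample.

The infinite intersections of $K_\omega$ with conjugates of hyperplane stabilizers fall into finitely many $K_\omega$-conjugacy classes. Apply (H4) inside $K_\omega$ to these and to $K_{\omega^\pm}$, obtaining $u$. Then apply Lemma 2.4, with $x$ ranging over generators of $H_C$.

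We check the hypothesis of Lemma 2.2. If a leaf is not thin for the line $r^\infty$, then for large $b$ it fellow-travels an entire block. After translating by $H_C$, this block runs along $\langle u\rangle$, hence near $\bar Y_\omega$. Apply (B′). By the choice of $u$, the subpath $\omega\cap Z'$ cannot be proper. So $Z'$ contains $\omega$, and $Z'=C$. The leaf is therefore $\bar Y_C$, which $r$ preserves.

Thus (A) and (B) persist. So does (C), because leaves of finite allowed trees have no inner cones. The image of $H_C$ now equals $K_\omega$ for every critical $\omega\subset C$.

*Step 3: filling.* We treat the unfilled subtrees $Z\subset C$ of diameter less than $L_n$ in order of size, one orbit at a time. Finally we treat $Z=C$. Let $H$ be the image of $F_Z$, or of $H_C$ in the last case. It is quasiconvex by (A). If it is finite, no move is needed.

Images of leaves of filled trees have bounded diameter. Suppose $\bar Y_Z$ has a sufficiently long overlap with the image of another leaf. Then $Z\cap Z'$ in (B′) is unfilled, so $Z\subset Z'$. If $Z=C$, this means $Z'=C$. In both cases $H$ preserves the other leaf.

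Applied to translates of $Y_Z$, this argument and (1) show that $H$ is almost malnormal. It also shows that all pairs are inner or thin for every sufficiently deep move of kind (a).

Perform such a move with $N$ as in (H2). Choose $N$ inside the kernel of the map to $Q_{n-1}$ and, for finite $Z$, inside $[H,H]$. Declare a finite $Z$ filled. Lemma 2.2 preserves (A)–(C). After the last move, remove the cells from the allowed family and choose $Q_n$.

**The limit.** Let $G$ be the direct limit of these quotients. It maps onto every $Q_n$, and these maps separate its elements. Parts (1) and (2) hold by construction. Part (4) holds because $C_n$ contains allowed paths with $L_n$ vertices.

For part (3), we may assume $\ell\ge2$. The path $\omega$ has no fork, since $G$ is infinite. So it is allowed at every stage. If it were never filled, (2) would hold in the limit and $K_\omega$ would be infinite. Hence $\omega$ lies in a cell of some $\Theta_n$. For $m<n$ use $(*)$. For $m\ge n$, the group $K_\omega$ embeds in $Q_m$ and has order at least $3^\ell$. ∎

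### 2.6. The Group $\Gamma$

Let $p\ge17$ be a prime, and put
$$R_m=\operatorname{End}\bigl((\mathbb F_p^d)^{\otimes Q_m}\bigr).$$
Left and right translation permute the tensor factors. They give commuting faithful homomorphisms $\mathsf l,\mathsf r$ from $G$ to the units of $\prod_mR_m$. Let $\mathsf M\cong M_d(\mathbb F_p)$ act, in every $R_m$, on the factor indexed by $1$.

For $K<G$, let $A_K$ be the ring generated by $\mathsf M$, $\mathsf l(K)$ and $\mathsf r(K)$. Put
$$\Gamma_K=\mathrm{EL}_3(A_K),\qquad R=A_G,\qquad\Gamma=\mathrm{EL}_3(R).$$
The group $\Gamma$ is finitely generated and residually finite. It has property (T) by [EJ].

Let $c(g)$ be the scalar $3\times3$ matrix $\mathsf l(g)\mathsf r(g)$. It commutes with $\mathsf M$, and we have
$$\Gamma_{\langle K,K'\rangle}=\langle\Gamma_K,\Gamma_{K'}\rangle,\qquad c(g)\Gamma_Kc(g)^{-1}=\Gamma_{gKg^{-1}}.$$
If $u^3=1$, then $\operatorname{diag}(u,u,u)=\operatorname{diag}(u,u^{-1},1)\operatorname{diag}(1,u^2,u^{-2})$, which is elementary by Whitehead's lemma. Hence $c(K)\subset\Gamma_K$ whenever $K$ is generated by lamps. In particular $c(G)\subset\Gamma$.

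We have $|\Gamma_K|\ge|K|$. Suppose $K$ is finite and embeds in $Q_n$. The projection of $A_K$ to $\prod_{m\ge n}R_m$ is a quotient of the finite ring $\mathsf M^{\otimes K}\rtimes(K\times K)$. Therefore
$$|\Gamma_K|\le\varphi(|Q_n|)\tag{3}$$
for an increasing function $\varphi$ depending only on $d$ and $p$.

## 3. Unitary Representations and Hecke type Operators

Let $\Gamma$ act on $\ell^2(\Gamma)$ on the left. Write $\Gamma_Z=\Gamma_{K_Z}$, and let $E_Z$ be the projection onto the $\Gamma_Z$-invariant vectors. It is the average over $\Gamma_Z$ if $K_Z$ is finite, and zero otherwise. Define $E_\tau$ likewise from $T_\tau$. Our Hecke type operator is
$$A=\sum_{e:\tau\to\tau'}E_\tau\,c(e)\,E_{\tau'},$$
summed over the oriented edges of $B$. It is a self-adjoint element of $\mathbb Q[\Gamma]$ with nonnegative coefficients.

Below, $o(1)$ denotes a quantity tending to zero as $p\to\infty$, with $B$ fixed, uniformly in $G$.

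### 3.1. Angles between Subgroups

**Lemma 3.1.** *Let a ring be generated by finite subrings $A_1,A_2$ that share a unital copy of $M_\nu(\mathbb F_p)$. In a unitary representation of its group $\mathrm{EL}_3$, let $E_1,E_2,E$ be the projections onto the vectors fixed by $\mathrm{EL}_3(A_1)$, by $\mathrm{EL}_3(A_2)$, and by both. Then*
$$\|E_2E_1-E\|\le4p^{-\nu/2}.$$

*Proof.* Put $\theta=p^{-\nu/2}\le\frac14$. The subgroups $e_{12}(A_1)$, $e_{23}(A_1)$ and $e_{31}(A_2)$ generate the whole group. Let $P_1,P_2,P_3$ be their averages.

Up to a permutation of indices, any two of them have the form $e_{12}(U)$, $e_{23}(V)$. Call their averages $P,P'$. Decompose the representation according to the characters $\chi$ of their commutator subgroup $e_{13}(UV)$, which both centralize.

If $\chi=1$, then $P$ and $P'$ commute. If $\chi\ne1$, then $Pe_{23}(v)P=0$ unless $\chi(Uv)=1$. These $v$ form a proper $M_\nu(\mathbb F_p)$-submodule of $V$, of index at least $p^\nu$. So $\|PP'P\|\le\theta^2$ on this part.

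Thus $PP'$ is within $\theta$ of the projection onto the common range. Writing $P_i^\perp=1-P_i$, the normal form for two projections gives
$$\|[P_i,P_j]\|\le2\theta,\qquad P_i^\perp P_j^\perp+P_j^\perp P_i^\perp\ge-\theta(P_i^\perp+P_j^\perp).$$
Hence $H=\sum_iP_i^\perp$ satisfies $H^2\ge(1-2\theta)H$, so $H\ge\frac12(1-E)$.

Let $\xi$ be a unit vector in the range of $E_1-E$, and put $\zeta=P_3\xi$. Then $E\zeta=0$, and $\|P_i^\perp\zeta\|\le2\theta$ for $i=1,2$. Consequently
$$\|E_2\xi\|^2\le\|\zeta\|^2\le2\langle H\zeta,\zeta\rangle\le16\theta^2.\qquad∎$$

All the rings $A_K$ contain $\mathsf M$. In particular,
$$\|E_vE_w-E_{\{v,w\}}\|=o(1),\qquad\|E_\tau E_{\tau'}\|=o(1)\tag{4}$$
for adjacent $v,w$ and for $\tau\ne\tau'$.

**Lemma 3.2.** *Let $Z$ be a finite subtree that contains no critical path and has $K_Z$ finite. Then $|\Gamma_Z|\ge p^{|Z|}$, and for all finite subtrees $Z',Z''\supset Z$,*
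$$\|E_{Z'}E_{Z''}-E_{Z'\cup Z''}\|\le4p^{-|Z|/2}.$$

*Proof.* We may assume $K_{Z'}$ and $K_{Z''}$ finite. Since $Z$ has no fork, it contains a path with $\ell$ vertices, where $d^\ell\ge|Z|$.

Let $m$ be least with $|Q_m|\ge\ell$. By Proposition 2.1(3), the image of $K_Z$ in $Q_m$ has order at least $\ell$, and $K_Z$ maps onto every earlier quotient. Let $z\in\prod_jR_j$ be the central idempotent equal to $0$ for $j<m$ and to $1$ for $j\ge m$.

We claim that $z\in A_{K_Z}$. This is clear if $m=0$. Otherwise some $g\in K_Z$ is trivial in $Q_{m-1}$ but not in $Q_m$. Let $a_{ij}$ be the matrix units of $\mathsf M$, and put $b_{ij}=\mathsf l(g)a_{ij}\mathsf l(g)^{-1}$. The two systems coincide before index $m$ and commute from index $m$ on. Therefore
$$z=\sum_{i,j}b_{i2}\,a_{j1}\,b_{22}\,a_{1j}\,b_{2i}.$$

It follows that for every $K\supset K_Z$,
$$\Gamma_K=\mathrm{EL}_3((1-z)R)\times\mathrm{EL}_3(zA_K),$$
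where the first factor does not depend on $K$. The ring $zA_{K_Z}$ contains $\ell$ commuting conjugates of $z\mathsf M$, hence a unital copy of $M_{d^\ell}(\mathbb F_p)$. This gives the lower bound on $|\Gamma_Z|$. Lemma 3.1, applied to the second factors, gives the estimate. ∎

### 3.2. Clusters

A *cluster* is either a cell or a finite subtree satisfying the hypotheses of Lemma 3.2. For a cell put $\Pi_C=E_C$. For a finite cluster with set of neighbours $\partial Z$, put
$$\Pi_Z=\sum_{U\subset\partial Z}(-1)^{|U|}E_{Z\cup U}.$$
If the projections $E_v$ commuted, $\Pi_Z$ would be the event that $Z$ is a connected component of the set of vertices where $E_v=1$.

**Lemma 3.3.** *Let $Z_0$ be a vertex or an edge of $\mathcal T$. For finitely supported $\xi,\zeta\in\ell^2(\Gamma)$,*
$$\langle E_{Z_0}\xi,E_{Z_0}\zeta\rangle=\sum_{\text{clusters }Z\supset Z_0}\langle\Pi_Z\xi,\Pi_Z\zeta\rangle+o(1)\|\xi\|\|\zeta\|.$$

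*Proof.* We explore from $Z_0$. A *state* is a finite subtree $Z$ with a set $V\subset\partial Z$ of rejected neighbours. Its operator is
$$\Pi_{Z,V}=\sum_{U\subset V}(-1)^{|U|}E_{Z\cup U}.$$
Start from $(Z_0,\emptyset)$. Stop if $K_Z$ is infinite, if $Z$ contains a critical path, or if $V=\partial Z$. Otherwise choose $w\in\partial Z\setminus V$ by a fixed rule, and split:
$$\Pi_{Z,V}=\Pi_{Z\cup w,V}+\Pi_{Z,V\cup w}.$$

After $j$ splittings there are at most $2^j$ states, each with $|V|\le j$ and $|Z|\ge(j+1)/(\Delta+1)$. The product of the two operators in a splitting would vanish if $E_{Z'}E_{Z''}=E_{Z'\cup Z''}$ held exactly. By Lemma 3.2 its norm is at most $8\cdot4^jp^{-|Z|/2}$. Discarding all cross terms thus costs at most
$$16\sum_{j\ge0}8^jp^{-(j+1)/(2\Delta+2)}\,\|\xi\|\|\zeta\|=o(1)\|\xi\|\|\zeta\|.$$

We have $\|E_Z\xi\|\le|\Gamma_Z|^{-1/2}\|\xi\|_1$. So the states still active after $j$ steps contribute at most $8^jp^{-(j+1)/(\Delta+1)}\|\xi\|_1\|\zeta\|_1$. For large $p$ this tends to zero with $j$.

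It remains to identify the terminal states. Those with $K_Z$ infinite have operator zero. Each finite cluster containing $Z_0$ occurs exactly once, with operator $\Pi_Z$.

Suppose finally that $Z$ contains a critical path of a cell $C$, and let $Z'\supset Z$ be a subtree. If $Z'\subset C$, then $E_{Z'}=E_C$. Otherwise an edge of $Z'$ leaves $C$. It forms a fork with the edge of $C$ that has the same origin and letter, so $E_{Z'}=0$.

Thus $\Pi_{Z,V}=E_C$ if $Z\subset C$ and $V\cap C=\emptyset$, and $\Pi_{Z,V}=0$ otherwise. For each cell $C\supset Z_0$, exactly one terminal state is of the first kind: the one reached by accepting precisely the vertices of $C$.

The case $\xi=\zeta$ and the Cauchy–Schwarz inequality give absolute convergence. ∎

## 4. Computation of the Spectrum

### 4.1. The Operator $A$

**Proposition 4.1.** *For $p$ large enough, depending only on $B$, the von Neumann algebra of $\Gamma$ contains a projection $P$ with*
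$$\|A-dP\|\le3\sqrt d,\qquad\operatorname{tr}P=\alpha:=\sum_{n\ge1}\frac1{|\Gamma_{C_n}|}.$$

*Proof.* Let $\xi$ be a finitely supported unit vector. For $v\in\mathcal T$ and a cluster $Z\ni v$, put
$$\xi_v=E_vc(g_v)\xi=c(g_v)E_{\tau(v)}\xi,\qquad f_Z(v)=\Pi_Z\xi_v.$$
For a cell, $c(\operatorname{Stab}C)\subset\Gamma_C$. Hence $f_C$ descends to the finite graph $C/\operatorname{Stab}C$, and we regard it as a function there.

By (4), $\sum_\tau\|E_\tau\xi\|^2\le1+o(1)$. Apply (4) and Lemma 3.3 to one lift of each vertex and of each oriented edge of $B$. Regrouping by orbits of clusters gives
$$\sum_{Z\bmod\pi_1B}\|f_Z\|^2\le1+o(1),$$
$$\langle A\xi,\xi\rangle=\sum_{Z\bmod\pi_1B}\langle\operatorname{Adj}_Zf_Z,f_Z\rangle+o(1),$$
where $\operatorname{Adj}_Z$ is the adjacency operator of $Z/\operatorname{Stab}Z$.

A finite cluster is a tree of degree at most $d$, so $\|\operatorname{Adj}_Z\|\le2\sqrt d$. For a cell the same bound holds off the constant functions, on which the eigenvalue is $d$.

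Define $\Psi:\ell^2(\Gamma)\to\bigoplus_n\operatorname{ran}E_{C_n}$ by
$$(\Psi\xi)_n=|\Theta_n|^{-1/2}\sum_{v\in\Theta_n}E_{C_n}c(g_v)\xi,$$
using any lifts of the vertices to $C_n$. This map records the constant parts of the functions $f_{C_n}$. We have shown that
$$\|\Psi\|^2\le1+o(1),\qquad\|A-d\,\Psi^*\Psi\|\le2\sqrt d+o(1).$$

The normalized indicator functions of the cosets $\Gamma_{C_n}x$ form an orthonormal basis of the target. The adjoint $\Psi^*$ sends each of them to a nonnegative vector of norm at least 1. So $N=\Psi\Psi^*-1$ has nonnegative entries in this basis, and
$$|\langle Ny,y\rangle|\le\langle N|y|,|y|\rangle\le o(1)\|y\|^2.$$
Hence $\Psi\Psi^*=1+o(1)$, and $\Psi^*\Psi$ is within $o(1)$ of its range projection $P$.

Finally, $\Psi$ commutes with right translations. Polar decomposition therefore identifies the range of $P$ equivariantly with $\bigoplus_n\operatorname{ran}E_{C_n}$, which has von Neumann dimension $\alpha$. ∎

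Fix such a $p$. Apply Proposition 2.1 with $\psi(x)=2^x\varphi(x)^{x^2}$, where $\varphi$ is as in (3).

The $n$-th partial sum of $\alpha$ can be written with denominator $q_n=\prod_{j\le n}|\Gamma_{C_j}|\le\varphi(|Q_n|)^n$. The remainder is positive and at most
$$\sum_{j\ge n}\psi(|Q_j|)^{-1}\le\varphi(|Q_n|)^{-|Q_n|^2}\le q_n^{-n}.$$
So $\alpha$ is a Liouville number, and is transcendental.

### 4.2. The Markov Operator

*Proof of Theorem 1.1(1)–(3).* Write $A=\sum a_gg$, and fix $\theta>0$ with all $\theta a_g\le1$. Let $N$ be large and odd, and put $\Lambda=\Gamma\times\mathbb Z/N$. This group is residually finite and has property (T).

Independently for each pair $\{g^{\pm1}\}$ and each pair $\{\pm j\}$ with $j\ne0$, put the elements $(g^{\pm1},\pm j)$ in $S$ with probability $\theta a_g$. By Hoeffding's inequality, some outcome satisfies
$$\sum_{j:(g,j)\in S}\chi(j)=\theta a_gN\,\mathbf 1_{\chi=1}+O(\sqrt{N\log N})$$
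for all $g$ and all characters $\chi$ of $\mathbb Z/N$. Add to $S$ a symmetric generating set of bounded size.

Let $P_0$ be the average over $\mathbb Z/N$. For large $N$,
$$\Bigl\|\frac{|S|}{\theta Nd}M-P\otimes P_0\Bigr\|\le\frac4{\sqrt d}.$$
If $d$ is large in terms of $\varepsilon$, this gives (1).

The point $\frac12$ stays outside the spectrum along the segment joining the two operators. The upper spectral projection of $M$ is thus homotopic to $P\otimes P_0$, and has trace $\alpha/N$. This gives (2). Part (3) follows from §1.1. ∎

## 5. Schreier Graphs

Choose a descending chain of finite-index normal subgroups of $\Lambda$ with trivial intersection. Then $\Lambda$ acts faithfully and level-transitively on the tree of their cosets. The Schreier graphs of the levels converge locally to the Cayley graph. So the proportion of their Markov eigenvalues above $r/2$ converges to the transcendental number $\alpha/N$.

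A sequence of finite graphs is *weakly contained* in a Cayley graph if it admits uniformly Lipschitz maps into it whose largest fibres have relative size tending to zero.

*Proof of Theorem 1.1(4).* Let $C=C_n$, and let $X_n$ be the quotient of $C\times\Gamma_C$ by the action $\gamma(v,x)=(\gamma v,c(\gamma)x)$ of $\operatorname{Stab}C$. A function on $X_n$ is an equivariant family $(\xi_v)_{v\in C}$ in $\ell^2(\Gamma_C)$.

Consider the form $\sum\langle E_w\xi_w,E_v\xi_v\rangle$, summed over the oriented edges of $C$ modulo $\operatorname{Stab}C$. It defines a weighted graph on $X_n$, with uniformly bounded degrees and total weight $d$ at each vertex.

Lemma 3.3 holds, with the same proof, with $C$ in place of $\mathcal T$. As in Proposition 4.1, the form is then at most $3\sqrt d\,\|\xi\|^2$ on functions orthogonal to the constants. So the $X_n$ are expanders.

The maps $(v,x)\mapsto c(g_v)^{-1}x$ from $X_n$ to $\Gamma$ are well defined. The images of adjacent vertices differ on the left by an element of the support of $A$. Each fibre has relative size at most $1/|\Gamma_{C_n}|$. ∎

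## 6. Concluding Remarks and Problems

The trace of a projection does not change on passing to a larger group. Hence every countable group containing $\Gamma$ also violates the Baum–Connes conjecture.

The finite groups $\Gamma_{C_n}$ are essential to the argument, since they absorb the cycles of the expanders. The first question is a form of Question 4 of [BG].

**Question 1.** Is there a torsion-free residually finite group whose Markov operator has a gap in its spectrum?

Our finite quotients involve special linear groups of unbounded rank.

**Question 2.** Does the Baum–Connes conjecture fail for a group acting faithfully on a regular rooted tree? Can such a group be generated by a finite automaton?
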